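\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\m}{\mathfrak m}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\define}[1]{\textbf{#1}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Vol}{Vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
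\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Poincar\'e duality and super Weil--Petersson volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study families of super hyperbolic surfaces with geodesic boundary and Berezin integration over their moduli spaces. We prove the super McShane--Mirzakhani identity in every genus and for every spin structure, by regarding a boundary length as an integral over an even subfamily of the super circle and moving that subfamily. We then construct super Fenchel--Nielsen charts in which our estimates remain uniform as the surface degenerates. It follows that the Berezin integrals defining the super Weil--Petersson volumes converge, that they satisfy the recursion proposed by Stanford and Witten, and that even and odd spin structures contribute equally. In particular, these integrals agree with the intersection numbers by which Norbury modelled them.
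\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A boundary geodesic of a hyperbolic surface can be measured one pair of pants at a time. Up to a null set, it is a disjoint union of gaps, each cut out by an embedded pair of pants \cite{McS,M1}. Mirzakhani integrated the resulting identity over moduli space and obtained a recursion for all Weil--Petersson volumes \cite{M1}.

In their work on Jackiw--Teitelboim supergravity, Stanford and Witten proposed that both steps carry over to super hyperbolic surfaces \cite[App.~D]{SW}. They computed the contribution of a super pair of pants and derived a recursion. Their derivation is a physical one, and leaves two mathematical problems. The first is the identity itself. Super lengths have nilpotent parts, which are not measures, and a set of length zero might contribute to them. The second is the integration. On a noncompact supermanifold a nilpotent change of coordinates can produce a boundary term \cite{Rot}, and there is no positivity with which to exchange a sum and an integral.

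We solve both problems for surfaces with geodesic boundary. In the first part of the paper we prove that, for any spin structure, the super length of a boundary component $\beta_1$ satisfies
\[
 \ell_{\beta_1}=\sum_P G_P .
\]
Here $P$ runs over the pairs of pants adjacent to $\beta_1$, the functions $G_P$ are explicit, and the series converges with all its derivatives (Theorem~\ref{thm:mcshane} and Corollary~\ref{cor:gap}). In the second part we prove that the integral of the symplectic Berezinian over moduli space converges when short geodesics are cut off by their super lengths (Theorem~\ref{thm:conv}), and that the limits obey the Stanford--Witten recursion (Theorem~\ref{thm:rec}).

The closest earlier results are the following. Huang, Penner and Zeitlin proved a super McShane identity for the once-punctured torus \cite{HPZ}. We know of no proof for any other topological type. Norbury replaced the Berezin integral by the integral of an Euler form over the ordinary moduli space of spin curves, and expressed it through a cohomology class $\Theta_{g,n}$ \cite{Nor}. He showed that the recursion for these intersection numbers is equivalent to his conjecture on the Br\'ezin--Gross--Witten tau function, which Chidambaram, Garcia-Failde and Giacchetto then proved \cite{CGG}. Thus the polynomials solving the recursion are known. What we prove, without using that work, is that they are the volumes of the super moduli spaces. We also prove the prediction of \cite{SW} that the two parities of spin structure have equal volume.\footnote{Eberhardt \cite{Eb} cites unpublished notes of Giacchetto on the vanishing of spin Chiodo classes. We have not seen them, and they may contain an algebro-geometric counterpart of this last statement.}

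Our starting point is an idea of Eder, Huerta and Noja \cite[\S5]{EHN}, who used it to compare formulations of supergravity. Over a base with odd directions, a family of supermanifolds has many underlying even subfamilies. Their Poincar\'e duals are cohomologous, so a closed form may be integrated over whichever is most convenient. Now $\ell_{\beta_1}$ is the integral of a closed form over an even circle in a family of super circles. The McShane identity is what one gets from an even circle passing through the endpoints of all the gaps. Such a circle need not be smooth, so the theorem of \cite{EHN} does not apply to it directly. We pass through finitely many endpoints at a time and control the error by a H\"older estimate. For real cross ratios, H\"older regularity was combined with the theorem of Birman and Series \cite{BS} in this way by Labourie and McShane \cite{LM}.

To integrate the identity we need the estimate to hold uniformly at infinity in moduli space. This is the main technical result of the paper. We show that a short geodesic of length $a$ is responsible for just two unbounded quantities, both odd and of size $a^{-1/2}$. An odd quantity occurs at most once in any monomial, so the total loss is at most $a^{-1}$. The Weil--Petersson measure $a\,da$ absorbs it.

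\medskip
\noindent\textbf{Structure of the paper.}
Section~\ref{sec:defs} fixes conventions and lists the classical results we use. Section~\ref{sec:circle} proves the identity. Section~\ref{sec:charts} builds the charts, proves the uniform estimate, and computes the measure from the relative Poincar\'e pairing. Section~\ref{sec:int} proves convergence of the volumes, and Section~\ref{sec:rec} the recursion. Appendix~\ref{app} contains three computations on a pair of pants.

\section{Main definitions: families of super hyperbolic surfaces}\label{sec:defs}

Throughout, $\Lambda=\R\oplus\m$ is a finite-dimensional supercommutative algebra with $\m^r=0$. The image of $x\in\Lambda$ in $\R$ is its \define{body} $x^\circ$. We study a family over a supermanifold $\cS$ by taking for $\Lambda$ the algebras of jets of functions at points of $\cS$.

We realize $G=\mathrm{OSp}(1|2)$ by even $3\times3$ matrices acting on columns $v=(x,\vartheta,y)$, with $x,y$ even and $\vartheta$ odd, and preserving
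\[
 \langle v,v'\rangle=xy'-yx'+\vartheta\vartheta'.
\]
We take the connected supergroup. Its reduced group $\SL_2(\R)$ acts on $w=(x,y)$, and $e_1,e_2$ is the standard basis of this $\R^2$. Let $\cN$ be the kernel of $G(\Lambda)\to\SL_2(\R)$.

For $u\in\R^2$, let $q_u$ be the real matrix $(w,\vartheta)\mapsto(\vartheta u,\det(u,w))$. For $\theta$ odd and $t$ even, put
\[
 E(\theta u)=1+\theta q_u,\qquad
 N(t|\theta)=\begin{pmatrix}1&\theta&t\\0&1&\theta\\0&0&1\end{pmatrix}.
\]
These lie in $G(\Lambda)$. We have $E(\theta e_1)=N(0|\theta)$ and $gE(\theta u)g^{-1}=E(\theta\,gu)$ for $g\in\SL_2(\R)$. Moreover,
\begin{equation}\label{eq:law}
 E(\theta u)E(\theta u')=E(\theta(u+u')),\qquad
 N(t|\theta)N(t'|\theta')=N(t+t'+\theta\theta'\,|\,\theta+\theta').
\end{equation}
The group acts on the \define{super circle} $\R\mathrm P^{1|1}$, where $(z|\theta)$ denotes the line through $(z,\theta,1)$.

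Let $\Sigma$ be a compact connected oriented surface of genus $g$, with boundary components $\beta_1,\dots,\beta_n$. We assume $n\geq1$ and $m=2g-2+n>0$.

\begin{definition}[Family of super hyperbolic surfaces]
A \define{family of super hyperbolic surfaces} over $\cS$ is a homomorphism $\rho\colon\pi_1\Sigma\to G(\cS)$ whose body $\rho^\circ$, at each point of $\cS$, lifts the holonomy of a hyperbolic metric with geodesic boundary on the oriented surface $\Sigma$. The choice of lift is the \define{spin structure}.
\end{definition}

For $\gamma\neq1$ the matrix $\rho(\gamma)$ is conjugate to $\diag(\delta_\gamma e^{\ell_\gamma/2},1,\delta_\gamma e^{-\ell_\gamma/2})$, with $\delta_\gamma=\pm1$ and $\ell_\gamma^\circ>0$. We call $\ell_\gamma$ the \define{super length}. We call $\gamma$ \define{Neveu--Schwarz} (NS) if $\delta_\gamma=-1$, and \define{Ramond} otherwise. A \define{fixed point} is a point $p\in\R\mathrm P^1$ fixed by some $\rho^\circ(\gamma)$ with $\gamma\neq1$. It is the body of a unique point $\hat p$ of the super circle fixed by $\rho(\gamma)$.

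On a pair of pants the three boundary signs have product $-1$, so any surface has an even number of Ramond boundary components. If there are none, the values $(1+\delta_\gamma)/2$ on simple closed curves define a quadratic form on the mod $2$ homology of the capped surface. Its Arf invariant is the \define{parity} of the spin structure \cite{Joh,Nat}.

\subsubsection*{\textbf{Interlude on ordinary hyperbolic surfaces}}
By a \define{curve} we mean an essential nonperipheral simple closed curve, up to isotopy. We use three standard facts \cite{Bus}. A simple geodesic of length $a$ has a collar of half-width $w(a)=\log\coth(a/4)$. A surface with boundary lengths at most $B$ has a pants decomposition with lengths at most some $L_0(g,n,B)$ (Bers). For fixed boundary lengths, the surfaces with no curve shorter than $\varepsilon$ form a compact subset of moduli space (Mumford).

Suppose $(g,n)\neq(0,3)$, and let $P$ be a geodesic pair of pants with embedded interior having $\beta_1$ as a boundary component. Let $L_P$ be the total super length of those boundary components of $P$ which are interior to $\Sigma$. For another boundary component $\gamma$ of $P$, lift the seam from $\beta_1$ to $\gamma$ to the universal cover, and project the lift of $\gamma$ at its end orthogonally onto $\beta_1$. The image is the \define{shadow} of $\gamma$. The \define{gaps} of $P$ are the one or two open arcs of $\beta_1$ left by the closed shadows of its interior boundary components.

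\begin{theorem}[{Mirzakhani \cite[\S\S3--4]{M1}}]\label{thm:classical}
The gaps of the various $P$ are disjoint and have total length $\ell^\circ_{\beta_1}$. Those of $P$ have length at most $Ce^{-L_P^\circ/2}$, where $C$ depends only on an upper bound for the boundary lengths of $\Sigma$.
\end{theorem}

\begin{lemma}[Counting]\label{lem:count}
Suppose that the boundary lengths, and the lengths $a_i$ of the curves of some pants decomposition, are at most $L_1$. Then the number of curves of length at most $L_1$ is bounded in terms of $g,n,L_1$. For each $s>0$ there are $C,c>0$, depending only on $g,n,L_1,s$, such that
\[
 \sum_Pe^{-sL_P^\circ}\leq C\prod_i a_i^{\,c-1}.
\]
\end{lemma}

\begin{proof}
A multicurve is determined by its Dehn--Thurston coordinates $(k_i,t_i)\in\Z_{\geq0}\times\Z$. Here $k_i$ is the intersection number with the $i$th curve, and $t_i$ is the twisting, or the multiplicity of that curve if $k_i=0$. By \cite[Prop.~3.5]{M2}, applied to the double, the twisting can be normalized so that the length is at least $c_1\sum_i(k_iw(a_i)+|t_i|a_i)$, with $c_1=c_1(g,n,L_1)>0$.

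For a curve of bounded length the $k_i$ are therefore bounded. If $k_i>0$, then $a_i$ is bounded below, so $t_i$ is bounded too. This gives the first claim. The sum is at most
\[
 \prod_i\Bigl(3+\sum_{k\geq1,\;t\in\Z}e^{-sc_1(kw(a_i)+|t|a_i)}\Bigr)\leq C\prod_i\bigl(1+a_i^{\,sc_1-1}\bigr).\qedhere
\]
\end{proof}

\section{Even subfamilies of the super circle}\label{sec:circle}

\subsection{Regularity of the fixed points}
Give $\Lambda$ a submultiplicative norm with $\|1\|=1$, and measure matrices and points $(z|\theta)$ by their largest entry. The \define{size} of $M\in\cN$ at a point $x$ of the upper half-plane $\HH$ is the maximum of $\|g^{-1}Mg\|$ over those $g\in\SL_2(\R)$ with $g\cdot i=x$. Moving $x$ a bounded distance changes the size by a bounded factor. Let $\tilde X\subset\HH$ be the universal cover of the body of our surface. It is a convex set.

\begin{definition}[Tame gauge]
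A \define{$K$-tame gauge} for $\rho$ is a map $\phi\colon\tilde X\to\cN$, not necessarily continuous, such that
\[
 \phi(\gamma x)=\rho(\gamma)\phi(x)\rho^\circ(\gamma)^{-1},
\]
and such that $\phi(x)^{-1}\phi(y)$ has size at most $K$ at $x$ whenever $d(x,y)\leq1$.
\end{definition}

Tame gauges exist. Choose a bounded set $F\subset\tilde X$ of orbit representatives, and put $\phi(\gamma x)=\rho(\gamma)\rho^\circ(\gamma)^{-1}$ for $x\in F$. Only finitely many translates of $F$ come within distance $1$ of $F$, so $K$ is finite. In a smooth family it is locally bounded on the base.

\begin{lemma}[Contraction]\label{lem:contr}
Let $\phi$ be a $K$-tame gauge and $x\in\tilde X$. Conjugate by $\SL_2(\R)$ so that $x=i$. The following hold with a constant $C=C(K,r)$.
\begin{enumerate}
\item If $p$ is a fixed point with $|p|\leq1$, then $\|\phi(x)^{-1}\hat p\|\leq C$.
\item If $p=0$ and $p'$ are fixed points with $|p'|\leq1$, then $\|\phi(x)^{-1}\hat p-\phi(x)^{-1}\hat p'\|\leq C|p'|^{1/4}$.
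\item For every $\gamma\neq1$ we have $\|\ell_\gamma\|\leq C(1+\ell_\gamma^\circ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After a rotation about $i$ we may assume $p=0$. Let $\Delta=\diag(e^{-1/2},1,e^{1/2})$, which acts by $(z|\theta)\mapsto(e^{-1}z\,|\,e^{-1/2}\theta)$. The points $x_k=\Delta^k\cdot i$, $k\geq0$, lie in $\tilde X$. Put
\[
 Y_k=\Delta^{-k}\phi(x_k)^{-1}\hat p,\qquad M_k=\Delta^{-k}\phi(x_k)^{-1}\phi(x_{k+1})\Delta^k .
\]
Then $\|M_k\|\leq K$ and $Y_k=M_k\Delta Y_{k+1}$. The entries of $M_k-1$ lie in $\m$, so the denominator of this fractional linear map expands as a finite geometric series. Hence
\begin{equation}\label{eq:step}
 Y_k=\Delta Y_{k+1}+F_k(Y_{k+1}),
\end{equation}
where $F_k$ is a polynomial map with coefficients in $\m$. Its degree and coefficients are bounded in terms of $K$ and $r$.

The sequence $Y_k$ is bounded, though a priori not uniformly in $p$. Indeed, let $p$ be the attracting point of $\gamma$. Each $x_k$ is within a bounded distance of some $\gamma^jx$, and $\phi(\gamma^jx)^{-1}\hat p=\rho^\circ(\gamma)^jY_0$. The matrices $\Delta^{-k}\rho^\circ(\gamma)^j$ stay in a compact subset of the stabilizer of $0$, which gives the bound. We may therefore iterate \eqref{eq:step} to get
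\[
 Y_k=\sum_{j\geq0}\Delta^jF_{k+j}(Y_{k+j+1}).
\]
All $Y_k$ vanish modulo $\m$. By this formula, a bound on all $Y_k$ in the quotient norm of $\Lambda/\m^l$ gives a bound on all $Y_k$ in $\Lambda/\m^{l+1}$. Induction on $l$ proves (1).

(2) Choose $j$ with $e^{-j-1}<|p'|\leq e^{-j}$, and define $Y'_k$ from $\hat p'$ using the same points $x_k$. For $k\leq j$ it is bounded, by (1) at $x_k$, and it satisfies \eqref{eq:step}. So for $k<j$,
\[
 Y_k-Y_k'=(\Delta+R_k)(Y_{k+1}-Y'_{k+1}),
\]
with bounded matrices $R_k$ whose entries lie in $\m$. In the expansion of $\prod_{k<j}(\Delta+R_k)$ only terms with fewer than $r$ factors $R_k$ survive. Thus $\|Y_0-Y_0'\|\leq C(1+j)^re^{-j/2}$, which proves (2).

(3) Take $x$ on the axis of $\gamma$, with attracting point $p=0$. Divide the segment from $x$ to $\gamma x$ into $\lceil\ell^\circ_\gamma\rceil$ equal steps $x_k$. Let $v_k$ be the vector with last entry $1$ representing $\phi(x_k)^{-1}\hat p$. Then $\phi(x_k)^{-1}\phi(x_{k+1})v_{k+1}=c_kv_k$, where $c_k-1\in\m$ is bounded by (1) and tameness. Multiplying these relations shows that $\phi(x)v_0$ is an eigenvector of $\rho(\gamma)$ with eigenvalue $\delta_\gamma e^{\ell_\gamma^\circ/2}\prod c_k$. So $\ell_\gamma=\ell_\gamma^\circ+2\sum\log c_k$.
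\end{proof}

\subsection{The super McShane--Mirzakhani identity}
Conjugate $\rho$ so that $\rho(\beta_1)$ is diagonal and $\tilde X$ lies over $z>0$. The quotient of $\{z^\circ>0\}\subset\R\mathrm P^{1|1}$ by $\rho(\beta_1)$ is a family of relative dimension $1|1$. It carries the closed relative form $dz/z$, whose integral over any underlying even circle is $\ell_{\beta_1}$.

Let $I$ be an arc of $\beta_1$ whose ends are the orthogonal projections of fixed points $0<p\leq p'$. Define its \define{super length} by
\[
 \hat I=\log\frac{z(\hat p')}{z(\hat p)},\qquad z(v)=\frac{\langle v,e_2\rangle}{\langle e_1,v\rangle}.
\]
This is the integral of $dz/z$ over any even arc from $\hat p$ to $\hat p'$. It is also the logarithm of a $G$-invariant cross ratio of $\hat p$, $\hat p'$ and the two points fixed by $\rho(\beta_1)$. Let $G_P$ be the total super length of the gaps of $P$.

\begin{lemma}\label{lem:arc}
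If $\rho$ has a $K$-tame gauge, then $\|\hat I\|\leq C|I|^{1/4}$ for every such arc with $|I|\leq\ell^\circ_{\beta_1}$. In particular $\|G_P\|\leq Ce^{-L_P^\circ/8}$. The constants depend only on $K$, $r$ and an upper bound for the boundary lengths.
\end{lemma}

\begin{proof}
Let $x$ be the projection of $p$, and now normalize so that $x=i$ and $p=0$. The axis of $\beta_1$ has ends $\pm1$, and $|p'|=\tanh(|I|/2)$. Apply $\phi(x)^{-1}$ to the four super points, which does not change their cross ratio. By Lemma~\ref{lem:contr} they become bounded, and the two over $p,p'$ differ by at most $C|I|^{1/4}$. The four pairings in the cross ratio have bodies of absolute value at least $1-\tanh(\ell_{\beta_1}^\circ/2)$. This gives the first bound, and Theorem~\ref{thm:classical} gives the second.
\end{proof}

\begin{theorem}[Super McShane--Mirzakhani identity]\label{thm:mcshane}
Let $(g,n)\neq(0,3)$. For every family of super hyperbolic surfaces over $\cS$, with any spin structure,
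\[
 \ell_{\beta_1}=\sum_PG_P .
\]
The series converges absolutely and locally uniformly on $\cS$, with all its derivatives.
\end{theorem}

\begin{proof}
Take for $\Lambda$ the jets of a fixed order at a point varying in a compact subset of a chart of $\cS$. The constants below are uniform in that point. Absolute convergence follows from Lemmas~\ref{lem:count} and~\ref{lem:arc}.

Fix $L$, and integrate $dz/z$ over an even circle through the endpoints of the gaps of all $P$ with $L_P^\circ\leq L$. In other words, telescope. We get
\[
 \ell_{\beta_1}-\sum_{L_P^\circ\leq L}G_P=\sum_J\hat J,
\]
where $J$ runs over the arcs between these gaps. Apply Lemma~\ref{lem:count} with $s=1/20$. There are at most $Ce^{sL}$ arcs $J$. By Theorem~\ref{thm:classical}, each has length at most
\[
 C\sum_{L_P^\circ>L}e^{-L_P^\circ/2}\leq Ce^{-(1/2-s)L}.
\]
By Lemma~\ref{lem:arc}, the sum of the $\hat J$ has norm at most $Ce^{sL-(1/2-s)L/4}=Ce^{-L/16}$. Let $L\to\infty$.
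\end{proof}

\section{Fenchel--Nielsen charts and the Poincar\'e pairing}\label{sec:charts}

The constants obtained so far deteriorate at infinity in moduli space. We now build charts in which they do not. The construction is an odd version of shearing along a lamination \cite{Bon}, with one odd parameter for each ideal triangle as in \cite{Bou,PZ}.

\subsection{Triangles and fans}\label{sec:fans}
An ideal triangle $T$ has vectors $u_1,u_2,u_3\in\R^2$ representing its vertices, with $u_1+u_2+u_3=0$ and $|\det(u_1,u_2)|=1$. They are unique up to a common sign, and we call them its \define{spinors}. Give $T$ an odd parameter $\theta_T$. A path crossing $T$ uses two sides, whose common vertex $v$ is the \define{pivot}. We assign to the crossing the element $E(\theta_Tu_v)$ if the pivot is on the left, and $E(-\theta_Tu_v)$ if it is on the right.

Consider a spin pair of pants $P$ with real boundary lengths $l_j$ and signs $\delta_j$. Put
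\[
 d=e^{(l_3-l_1-l_2)/2},\quad A_j=\delta_je^{-l_j/2},\quad
 h_j=\begin{pmatrix}A_j&-(A_j^2+d)/A_j\\0&1/A_j\end{pmatrix},\quad
 J=\begin{pmatrix}0&-\sqrt d\\1/\sqrt d&0\end{pmatrix}.
\]
Its group is freely generated by $h_1$ and $Jh_2J^{-1}$, whose product has trace $-2\delta_1\delta_2\cosh(l_3/2)$. These generators pair the outer sides of the triangles $T=(0,1,\infty)$ and $T'=(-d,0,\infty)$. We obtain the usual ideal triangulation spiralling to the three boundary components. When a vertex is placed at $\infty$, the triangles there are vertical strips accumulating to the left on a boundary geodesic. The triangulation does not depend on the labelling.

We choose the spinors $u_\infty=e_1$, $u_0=e_2$ for $T$ and $u_\infty=\sqrt d\,e_1$, $u_0=-e_2/\sqrt d$ for $T'$. Write $\psi,\xi$ for their parameters.

A \define{fan} is a run of consecutive crossings with the same pivot. Moving left from the edge $(0,\infty)$, we cross $T'$ and then $h_1T$. This pair contributes $N(0|-\sqrt d\,\xi)N(0|-A_1\psi)$. Its translate by $h_1^k$ has width $A_1^{2k}(d+A_1^2)$. By \eqref{eq:law}, the translates with $k$ in an interval bounded below contribute in total
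\begin{equation}\label{eq:fan}
 N\Bigl(-\sqrt d\,A_1\psi\xi\sum_kA_1^{2k}\ \Big|\ -\eta\sum_kA_1^k\Bigr),\qquad \eta=\sqrt d\,\xi+A_1\psi .
\end{equation}
There are no cross terms because $\eta^2=0$. The sums converge if the interval is infinite. By relabelling, each boundary component $j$ of $P$ has a linear form $\eta_{P,j}$ of this kind.

\subsection{The charts}
Fix a spin structure $\sigma$ and a pants decomposition $\cP$ of $\Sigma$, with Fenchel--Nielsen coordinates $a_i,\tau_i$ and boundary lengths $b_j$. Triangulate each pair of pants as above. This gives $2m$ triangles, each with an odd parameter $\theta_T$. Choose spinors for their lifts $\rho^\circ$-equivariantly and continuously in $(a,\tau,b)$. A \define{leaf} is a lift of an edge, of a curve of $\cP$, or of a boundary component.

If all $a_i,b_j$ are at most $L_1$, a segment of bounded length meets a bounded number of maximal fans. Indeed, by the collar lemma it crosses boundedly many lifts of curves of $\cP$. At each other change of pivot it joins opposite sides of an ideal quadrilateral. The shear $\log d$ of that quadrilateral is bounded, so these sides are a definite distance apart.

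For leaves $\lambda,\lambda'$ we can therefore define $\Phi(\lambda,\lambda')\in\cN$ as the ordered product of the crossings from $\lambda$ to $\lambda'$. It is $\rho^\circ$-equivariant, and
\[
 \Phi(\lambda,\lambda')\Phi(\lambda',\lambda'')=\Phi(\lambda,\lambda'').
\]
This is clear if one leaf separates the other two. Otherwise the three leaves lie on or beyond the three sides of one triangle, and it follows from \eqref{eq:law} and $u_1+u_2+u_3=0$. For a base leaf $\lambda_0$, the formula
\begin{equation}\label{eq:chart}
 \rho(\gamma)=\Phi(\lambda_0,\gamma\lambda_0)\,\rho^\circ(\gamma)
\end{equation}
thus defines a family of super hyperbolic surfaces. Changing $\lambda_0$ conjugates it.

\begin{prop}[Super Fenchel--Nielsen charts]\label{prop:chart}
Every family with spin structure $\sigma$ is locally conjugate to a pullback of \eqref{eq:chart}, uniquely up to $\theta\mapsto-\theta$. The coordinates $a_i,b_j$ are super lengths, and $\partial/\partial\tau_i$ is the twist along the $i$th curve. The restriction of $\rho$ to a union of pairs of pants is given by the coordinates belonging to it.
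\end{prop}

\begin{proof}
The last claim is immediate from the construction. If $\lambda_0$ is the axis of a boundary component or of a curve $\gamma$ of $\cP$, then $\rho(\gamma)=\rho^\circ(\gamma)$. Changing the twist about $\gamma$ moves all triangles and spinors on one side of $\lambda_0$ by a translation along it. This gives the second claim.

At $\theta=0$, the vectors $\partial/\partial\theta_T$ define classes in $H^1(\Sigma;\R^2_{\rho^\circ})$, a space of dimension $2m$. They are independent, since on each pair of pants the two classes have nondegenerate Gram matrix (Lemma~\ref{lem:gram}). Hence the conjugation map from $G$ times the chart to $\operatorname{Hom}(\pi_1\Sigma,G)$ is an isomorphism on odd tangent spaces. On reduced spaces it is a double cover of the locus of lifts of type $\sigma$, by classical Teichm\"uller theory. It is therefore a double cover of supermanifolds. The deck transformation comes from $-1\in\SL_2(\R)$, which negates all $\theta_T$.
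\end{proof}

We write $\cT_\sigma(b)$ for the resulting \define{super Teichm\"uller space} with fixed real boundary lengths $b$. The sign ambiguity affects neither even functions nor the measure defined below.

\subsection{The uniform estimate}
At a real point $(a,\tau,b)$, the family \eqref{eq:chart} is defined over the Grassmann algebra $\Lambda$ on the $\theta_T$. We give this algebra a norm which depends on the point.

\begin{definition}[Adapted norm]
Take the Grassmann algebra on the $\theta_T$ and on further generators $\zeta_{P,j}$, one for each boundary component of each pair of pants of $\cP$. Norm it by the sum of the absolute values of the coefficients. The \define{adapted norm} on $\Lambda$ is the quotient norm under $\zeta_{P,j}\mapsto\eta_{P,j}/\sqrt{l_{P,j}}$, where $l_{P,j}$ is the length of that component.
\end{definition}

This norm is submultiplicative, and $\|1\|=1$.

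\begin{theorem}[Uniform tameness]\label{thm:tame}
Suppose all $a_i,b_j$ are at most $L_1$. There are constants $K,C$, depending only on $g,n,L_1$, with the following properties in the adapted norm.
\begin{enumerate}
\item The representation \eqref{eq:chart} has a $K$-tame gauge.
\item The coefficient of $\prod_T\theta_T$ in $f\in\Lambda$ is at most $C\|f\|\prod_ia_i^{-1}\prod_jb_j^{-1/2}$ in absolute value.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Assign equivariantly to each $x\in\tilde X$ a leaf $\lambda(x)$ within distance $1$, and put $\phi(x)=\Phi(\lambda_0,\lambda(x))$. This has the required equivariance. If $d(x,y)\leq1$, then $\phi(x)^{-1}\phi(y)=\Phi(\lambda(x),\lambda(y))$ is a product of boundedly many fans, crossed by a segment near $x$ of length at most $3$. It suffices to show that each fan has bounded size at some point of this segment.

Put the pivot at $\infty$ as in \S\ref{sec:fans}, and let $D$ be the width of the fan. A geodesic crossing a vertical strip of width $D$ has height $y\geq D/2$ at the middle of the strip. At that point $N(t|\theta)$ has size comparable to $\|N(t/y\,|\,\theta/\sqrt y)\|$. So we need the bounds $\|t\|\leq CD$ and $\|\theta\|\leq C\sqrt D$.

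A single triangle of width $D'\leq D$ contributes $N(0|\pm\sqrt{D'}\,\theta_T)$, which satisfies them. Apart from at most two such triangles, the fan contributes \eqref{eq:fan} or its inverse. Since $d$ is bounded above and below, we have $\sum A_1^{2k}\leq CD$, and this bounds $t$. Summing the geometric series gives
\[
 \Bigl(\sum_k|A_1|^k\Bigr)^2\leq\frac{1+|A_1|}{1-|A_1|}\sum_kA_1^{2k}\leq\frac{CD}{l_1}.
\]
Since $\|\eta\|\leq\sqrt{l_1}$, this bounds $\theta$.

(2) The forms $\eta_{P,j}$ have bounded coefficients, and a monomial contains each $\zeta_{P,j}$ at most once. Among the $l_{P,j}$, each $a_i$ occurs twice and each $b_j$ once.
\end{proof}

\subsection{Orientations and gap functions}
A Berezin integral needs an orientation of the odd tangent space $H^1(\Sigma;\R^2_{\rho^\circ})$. In the spirit of \cite{SW}, we use the sign of Reidemeister torsion. A free basis of $\pi_1\Sigma$ presents $H^1$ as the cokernel of an injection $\R^2\to(\R^2)^{m+1}$ of oriented spaces, and so orients it. Nielsen moves act on cocycles with determinant $1$. Hence this \define{torsion orientation} is independent of the basis and is preserved by mapping classes.

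The local system is acyclic on each curve $\gamma$ of $\cP$, so $H^1(\Sigma)=\bigoplus_PH^1(P)$. Torsion is multiplicative in the Mayer--Vietoris sequence. There are no additional signs, because all cochain and cohomology groups have even dimension \cite{Tur}. The orientations of the two sides therefore differ by
\begin{equation}\label{eq:sign}
 \prod_{\gamma\in\cP}\operatorname{sign}\det(1-\rho^\circ(\gamma))=\prod_{\gamma\in\cP}(-\delta_\gamma).
\end{equation}

For a pair of pants, let $\nu_P$ be the product of its two odd coordinates in positively oriented order. Relabelling changes the coordinates by a signed permutation, so $\nu_P$ is a canonical function. By Lemma~\ref{lem:or}, $\nu_P=\delta_1\delta_2\psi\xi$. Put
\[
 s_0=\sech\frac{l_1+l_2+l_3}4,\qquad s_j=\sech\frac{l_1+l_2+l_3-2l_j}4,\qquad
 S_2=\log\frac{\cosh\frac{l_3}2+\cosh\frac{l_1+l_2}2}{\cosh\frac{l_3}2+\cosh\frac{l_1-l_2}2},
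\]
and define $S_3$ by exchanging the indices $2$ and $3$. We can now make Theorem~\ref{thm:mcshane} explicit.

\begin{corollary}[Gap functions]\label{cor:gap}
Let $P$ have super boundary lengths $l_1=\ell_{\beta_1}$, $l_2$, $l_3$. If the second and third components are both interior to $\Sigma$, then
\[
 G_P=l_1-S_2-S_3+\nu_P\,(s_0+\delta_1s_1).
\]
If only the second is interior, then
\[
 G_P=l_1-S_2+\tfrac12\nu_P\,(s_0+\delta_1s_1+\delta_2s_2-\delta_3s_3).
\]
\end{corollary}

\begin{proof}
Subtract from $l_1$ the super lengths of the shadows, given by Lemma~\ref{lem:shadow}.
\end{proof}

\subsection{The measure}
Locally on $\cT_\sigma(b)$, represent $\rho$ by a family $\mathcal A$ of flat connections on $\Sigma$ which is independent of the parameters near $\partial\Sigma$. The \define{super Weil--Petersson form} is the relative Poincar\'e pairing
\[
 \omega(v,w)=\int_\Sigma2\str(\partial_v\mathcal A\wedge\partial_w\mathcal A),
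\]
as in \cite{Gol,SW}. By Stokes' theorem it does not depend on the choice of $\mathcal A$. It is closed, being the pullback of a form with constant coefficients.

\begin{definition}[Super Weil--Petersson measure]
In coordinates whose odd part $\theta_1,\dots,\theta_{2m}$ is positively oriented, $\mu$ is $(2\pi)^{-m}|\Ber\omega|^{1/2}$ times the coordinate Berezin density. The latter is normalized by $\int\theta_{2m}\cdots\theta_1=1$. The bars mean that the sign is chosen to make the body positive.
\end{definition}

The following is the analogue of Wolpert's formula \cite{Wol}. Stanford and Witten obtain the corresponding factorization from torsion.

\begin{prop}[Product formula]\label{prop:measure}
In the chart of $\cP$, let $f_{\mathrm{top}}$ denote the coefficient of $\prod_P\nu_P$ in a compactly supported function $f$. Then
\[
 \int f\mu=\Bigl(-\frac1{8\pi}\Bigr)^m\prod_{\gamma\in\cP}(-\delta_\gamma)\int f_{\mathrm{top}}\prod_ida_i\,d\tau_i .
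\]
In particular, on a pair of pants, $\int\mu_P=0$ and $\int\nu_P\,\mu_P=-1/(8\pi)$.
\end{prop}

\begin{proof}
For a pair of pants, $\omega$ is an even closed $2$-form on $\R^{0|2}$. Write it as $Q_0+\psi\xi\,Q_1$, with $Q_0,Q_1$ real quadratic polynomials in the commuting variables $d\psi,d\xi$. Closedness forces $Q_1=0$. By Lemma~\ref{lem:gram}, $|\Ber\omega|^{1/2}=1/4$.

In general, put $X=\diag(\frac12,0,-\frac12)$, so that $2\str X^2=1$. On an annulus about the $i$th curve, with angular coordinate $s\in\R/\Z$, choose a gauge in which $\mathcal A=a_iX\,ds$, with a constant transition function for the sign $\delta$. The twist is represented by $X\,dk$, where $k$ rises from $0$ to $1$ across the annulus. Hence $\omega(\partial/\partial\tau_i,\cdot)=\pm da_i$.

A variation of the $\theta_T$ fixes all lengths, so it has a representative vanishing on these annuli. The pairing of two such variations is then the sum of their pairings on the pairs of pants. Row and column operations give $|\Ber\omega|^{1/2}=4^{-m}$. The sign is \eqref{eq:sign}, together with $\int\theta_1\cdots\theta_{2m}=(-1)^m$.
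\end{proof}

\section{Berezin integration on moduli space}\label{sec:int}

Let $\Mod$ be the mapping class group of $\Sigma$, preserving each boundary component setwise. Let $\mathfrak S$ be a $\Mod$-invariant set of spin structures and put $\cT=\coprod_{\sigma\in\mathfrak S}\cT_\sigma(b)$. For an invariant even function $f$ whose support is compact modulo $\Mod$, define
\[
 \int_\cM f\mu=\frac12\int_\cT\varpi f\mu,\qquad\text{where}\quad\sum_{h\in\Mod}\varpi\circ h=1 .
\]
Here $\varpi$ is any even function for which the sum is locally finite and $\varpi f$ has compact support. Inserting a second such partition shows that the choice does not matter. The factor $\frac12$ accounts for the automorphism $-1$ of a spin structure.

Fix a smooth function $\chi\colon\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

\begin{definition}[Volume]
Let $\chi_\varepsilon=\prod_\gamma\chi(\ell_\gamma/\varepsilon)$, a locally finite product over all curves. Put
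\[
 \Vol^\varepsilon(\mathfrak S;b)=\int_\cM\chi_\varepsilon\,\mu,\qquad \Vol(\mathfrak S;b)=\lim_{\varepsilon\to0}\Vol^\varepsilon(\mathfrak S;b).
\]
\end{definition}

The first integral exists by Mumford's theorem. It involves no choice of coordinates or of a projection to the reduced space.

\begin{theorem}[Convergence]\label{thm:conv}
The limit $\Vol(\mathfrak S;b)$ exists and is independent of $\chi$. Given $B$, there are $L_1,C,\varepsilon_0>0$ such that, for $b\in(0,B]^n$, $\varepsilon<\varepsilon_0$ and every invariant even function $f$,
\begin{equation}\label{eq:bound}
 \Bigl|\int_\cM\chi_\varepsilon f\mu\Bigr|\leq C\prod_jb_j^{-1/2}\sum_{[\cP]}\int_{0<a_i\leq L_1}\sup_{\tau,\sigma}\|f\|\ \prod_ida_i .
\end{equation}
The sum is over the finitely many topological types of pants decomposition, and the norm is the adapted one. In particular $|\Vol^\varepsilon(\mathfrak S;b)|\leq C\prod_jb_j^{-1/2}$.
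\end{theorem}

\begin{proof}
Let $L_0\geq B$ be a Bers constant and put $L_1=2L_0$. Define
\[
 w_\cP=\prod_{\gamma\in\cP}\bigl(1-\chi(\ell_\gamma/L_0)\bigr),\qquad \varpi_\cP=w_\cP\Big/\sum_{\cP'}w_{\cP'} .
\]
The denominator has body at least $1$, so the $\varpi_\cP$ form an equivariant partition of unity. Work in the chart of $\cP$, on the support of $\varpi_\cP$. There all $a_i\leq L_1$. By Lemma~\ref{lem:count} only boundedly many $w_{\cP'}$ are nonzero. The super lengths occurring in them are bounded, by Theorem~\ref{thm:tame}(1) and Lemma~\ref{lem:contr}(3). Taylor expansion in their nilpotent parts gives $\|\varpi_\cP\|\leq C$. For small $\varepsilon$ the collar lemma gives $\chi_\varepsilon=\prod_i\chi(a_i/\varepsilon)$, which contains no odd coordinates.

The integral is the sum over $[\cP]$ of the integrals of $\frac12\varpi_\cP\chi_\varepsilon f\mu$ over $\cT$ modulo the stabilizer of $\cP$. By the naturality of \eqref{eq:chart}, this stabilizer acts classically on $(\sigma,a,\tau)$ and by signed permutations on the $\theta_T$. We may therefore integrate out the $\theta_T$ first, by Proposition~\ref{prop:measure}. What remains is an ordinary integral of a constant multiple of
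\[
 \pm\prod_i\chi(a_i/\varepsilon)\,(\varpi_\cP f)_{\mathrm{top}}
\]
over a fundamental domain contained in $\{0\leq\tau_i\leq a_i\}$. The twists contribute at most $\prod a_i$, which cancels the factor $\prod a_i^{-1}$ of Theorem~\ref{thm:tame}(2). This proves \eqref{eq:bound}.

For $f=1$, dominated convergence shows that the limit exists. Its value does not involve the function used in $\chi_\varepsilon$, which can be varied while keeping the $\varpi_\cP$ fixed.
\end{proof}

\section{The Stanford--Witten recursion}\label{sec:rec}

Take all boundary components to be NS. Let $V^+_{g,n}(b)$ be the volume of the even spin structures. Let $V^-_{g,n}(b)$ be the volume of the odd ones, with the torsion orientation reversed, and put $V_{g,n}=V^+_{g,n}+V^-_{g,n}$. The relative orientation of the two parities is a choice, and the theorem determines the result of either choice. Set
\[
 H(x,y)=\frac1{4\pi}\Bigl(\sech\frac{x-y}4-\sech\frac{x+y}4\Bigr).
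\]

\begin{theorem}[Stanford--Witten recursion]\label{thm:rec}
The volumes $V_{g,n}$ are polynomials in the $b_j^2$. We have $V_{0,3}=0$ and $V_{1,1}=1/16$. In all other cases, with $K=\{2,\dots,n\}$,
\begin{equation}\label{eq:rec}
\begin{split}
 b_1V_{g,n}(b_1,b_K)={}&\frac12\int_0^\infty\!\!\int_0^\infty xy\,H(x+y,b_1)\,Q(x,y)\,dx\,dy\\
 &+\frac14\sum_{j\in K}\int_0^\infty x\,\bigl(H(x,b_1+b_j)+H(x,b_1-b_j)\bigr)V_{g,n-1}(x,b_{K\setminus j})\,dx,
\end{split}
\end{equation}
where, omitting surfaces of nonnegative Euler characteristic,
\[
 Q(x,y)=V_{g-1,n+1}(x,y,b_K)+\sum_{\substack{g_1+g_2=g\\I\sqcup I'=K}}V_{g_1,|I|+1}(x,b_I)\,V_{g_2,|I'|+1}(y,b_{I'}).
\]
Moreover, for any prescribed boundary signs, NS or Ramond, the total volume of all spin structures in the torsion orientation is zero. In particular $V^+_{g,n}=V^-_{g,n}$.
\end{theorem}

\begin{proof}
We induct on $m$. The case $(0,3)$ is Proposition~\ref{prop:measure}. Fix $b$, and write the identity of Theorem~\ref{thm:mcshane} as $b_1=f_L+r_L$, where
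\[
 f_L=\sum_P\bigl(1-\chi(L_P-L)\bigr)G_P,\qquad r_L=\sum_P\chi(L_P-L)\,G_P .
\]

\smallskip\noindent(1) \emph{The tail.}
In the charts appearing in \eqref{eq:bound}, Theorem~\ref{thm:tame} allows us to use Lemmas~\ref{lem:contr} and~\ref{lem:arc} with uniform constants. Together with Lemma~\ref{lem:count}, they give
\[
 \|r_L\|\leq C\sum_{L_P^\circ\geq L}(1+L_P^\circ)^{2m}e^{-L_P^\circ/8}
 \leq Ce^{-L/20}\sum_Pe^{-L_P^\circ/20}\leq Ce^{-L/20}\prod_ia_i^{\,c-1}.
\]
The last product is integrable. By \eqref{eq:bound}, for every $\mathfrak S$,
\begin{equation}\label{eq:tail}
 b_1\Vol^\varepsilon(\mathfrak S;b)=\int_\cM\chi_\varepsilon f_L\,\mu+O(e^{-L/20}),
\end{equation}
uniformly in $\varepsilon<\varepsilon_0$.

\smallskip\noindent(2) \emph{Unfolding.}
Fix $L$. The sum $f_L$ is locally finite and $\chi_\varepsilon$ has compact support in $\cM$. So the sum over each orbit of pairs of pants unfolds to a compactly supported integral over $\cT$ modulo the stabilizer of $P$. If $P$ has two distinct interior boundary curves, we order them and include a factor $\frac12$.

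Let $\Sigma'$ be the complement of $P$. If $\varepsilon$ is small in terms of $L$, the collar lemma shows that no curve of length at most $2\varepsilon$ crosses $\partial P$ on the support of the integrand. Then $\chi_\varepsilon$ is the cutoff function of $\Sigma'$, times a factor $\chi(x/\varepsilon)$ for each interior boundary curve of $P$, of length $x$.

Assume $(g,n)\neq(1,1)$. The stabilizer is an extension of the mapping class group of $\Sigma'$ by the Dehn twists about these curves. Insert the partition of unity $\varpi_\cP$ of $\Sigma'$, and use charts of decompositions containing $P$. By Proposition~\ref{prop:chart} the integrand does not depend on the twists about $\partial P$, and by Proposition~\ref{prop:measure} the measure is a product.

It is convenient to compute $U^\varepsilon=2\Vol^\varepsilon$, which has no factor $\frac12$. Apart from the cutoff factors in the lengths, the contributions to $2\int_\cM\chi_\varepsilon f_L\mu$ are as follows.
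\begin{itemize}
\item Each interior boundary curve of $P$, with sign $\delta$, gives $-\delta\,x\,dx$.
\item The pair of pants gives $\int G_P\,\mu_P$.
\item Each component of $\Sigma'$ gives its own $U^\varepsilon$.
\end{itemize}
We must also sum over spin structures. Compatible spin structures on $P$ and $\Sigma'$ glue in two ways if $\Sigma'$ is connected and meets $P$ in two curves. Otherwise they glue in one way.

\smallskip\noindent(3) \emph{The sum over spin structures.}
To compute $V_{g,n}$, weight each spin structure by the sign of its parity. Suppose an interior boundary curve $\gamma$ of $P$ is Ramond. Since $\partial\Sigma$ is NS, $\gamma$ is nonseparating. The two gluings then differ by the class Poincar\'e dual to $\gamma$. The quadratic form takes the value $1$ on $\gamma$, so they have opposite parities and their contributions cancel.

Thus all boundary components of $P$ may be taken to be NS. The parity is then the sum of the parities of the components of $\Sigma'$. In the two cases of Corollary~\ref{cor:gap}, Proposition~\ref{prop:measure} gives
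\[
 \int G_P\,\mu_P=\tfrac12H(x+y,b_1),\qquad
 \int G_P\,\mu_P=\tfrac14\bigl(H(x,b_1+b_j)+H(x,b_1-b_j)\bigr).
\]
With $U^\varepsilon_{g,n}$ denoting the weighted sums, the pairs of pants with two interior curves contribute
\[
 \frac12\iint xy\cdot\tfrac12H(x+y,b_1)\Bigl(2U^\varepsilon_{g-1,n+1}+\sum U^\varepsilon_{g_1,|I|+1}U^\varepsilon_{g_2,|I'|+1}\Bigr)dx\,dy,
\]
with the cutoff factors inserted. The others contribute $\sum_j\int x\,(\int G_P\mu_P)\,U^\varepsilon_{g,n-1}\,dx$, likewise cut off. Dividing by $2$ gives the right side of \eqref{eq:rec}, with cut-off volumes and cutoff factors.

\smallskip\noindent(4) \emph{The limits.}
Let $\varepsilon\to0$ with $L$ fixed. The lengths $x,y$ are at most $L+2$, so Theorem~\ref{thm:conv} provides dominated convergence. Then let $L\to\infty$. By induction the volumes in the integrand are polynomials, and $H$ decays exponentially in its first argument. So \eqref{eq:tail} gives \eqref{eq:rec}. Polynomiality is preserved because
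\[
 \int_0^\infty x^{2k+1}H(x,y)\,dx=\frac1{4\pi}\int_\R(t+y)^{2k+1}\sech\frac t4\,dt
\]
is an odd polynomial in $y$. For $k=0$ it equals $y$.

For $(g,n)=(1,1)$, the pair of pants is $\Sigma$ cut along one curve. Its stabilizer also contains the elliptic involution, which gives a factor $\frac12$, and there are two gluings. The Ramond terms cancel as before. Hence
\[
 2b_1V_{1,1}=\frac12\cdot2\int_0^\infty x\cdot\tfrac12H(2x,b_1)\,dx=\frac{b_1}8 .
\]

\smallskip\noindent(5) \emph{The torsion orientation.}
Now sum over all spin structures with given boundary signs, without weights. For $(1,1)$ the boundary is necessarily NS. By Corollary~\ref{cor:gap}, $\int G_P\mu_P$ does not depend on the sign $\delta$ of the interior curve. The factor $-\delta$ therefore makes the NS and Ramond terms cancel. For $m>1$, every term in step (2) contains the total cut-off volume of a smaller surface with prescribed boundary signs. By induction this tends to zero with $\varepsilon$. Dominated convergence and \eqref{eq:tail} complete the proof.
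\end{proof}

For example, $V_{1,2}=1/32$ and $V_{2,1}(b)=3(b^2+12\pi^2)/1024$.

\begin{corollary}[Berezin volumes as intersection numbers]
For $n\geq1$ and $2g-2+n>0$,
\[
 V_{g,n}(b)=2^{1-g-n}\int_{\overline{\mathcal M}_{g,n}}\Theta_{g,n}\exp\Bigl(2\pi^2\kappa_1+\frac12\sum_jb_j^2\psi_j\Bigr).
\]
\end{corollary}

\begin{proof}
By \cite{Nor} and \cite{CGG}, the integrals on the right satisfy \eqref{eq:rec} with $\frac14$ replaced by $\frac12$. Their initial values are $0$ for $(0,3)$ and $1/8$ for $(1,1)$. Multiplication by $2^{1-g-n}$ converts these into the recursion and initial values of Theorem~\ref{thm:rec}.
\end{proof}

\begin{remark}[Conventions and scope]
In the normalization of \cite{SW} the volumes are $(-2)^nV_{g,n}$, by the comparison in \cite{Nor}. We have assumed positive boundary lengths throughout. Cusps are not treated here, and in particular neither are Ramond punctures.
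\end{remark}

\appendix
\section{Computations on a pair of pants}\label{app}

We use the notation of \S\ref{sec:fans}, with base leaf $(0,\infty)$. The fan at $\infty$ is given by \eqref{eq:fan}. The fan at $0$ crosses $T$ and then $Jh_2J^{-1}T'$, and this pair contributes $J\,N(0|-\sqrt d\,\psi)N(0|A_2\xi)\,J^{-1}$. So the fan at $0$ is the $J$-conjugate of \eqref{eq:fan}, with $A_2$ in place of $A_1$ and with
\[
 \eta'=\sqrt d\,\psi-A_2\xi
\]
in place of $\eta$. Note that $\eta'\eta=(d+A_1A_2)\psi\xi$, and that $|A_1A_2|=de^{-l_3/2}<d$.

\begin{lemma}[The pairing]\label{lem:gram}
At $\psi=\xi=0$, the matrix of $\omega$ in the basis $\partial_\psi,\partial_\xi$ is diagonal, with entries $\pm4$.
\end{lemma}

\begin{proof}
Identify $u\in\R^2$ with $q_u$. Then $2\str(q_uq_{u'})=-4\det(u,u')$. On the interior of $P$, the class of $\partial_\psi$ is represented by a closed $\R^2$-valued form $\alpha$ supported in $T$. There $\alpha=df$, where $f$ is constant near each side and changes by $\pm u_v$ across the spike at $v$, staying parallel to $u_v$. Define $\alpha'$ in the same way on $T'$.

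Near a boundary component, both forms take values in the flat line spanned by the spinors of the corresponding vertex. This line has holonomy $A_j^{\pm1}\neq1$, so both forms have primitives in it. Subtracting differentials of cut-off primitives makes them compactly supported. It does not change their wedge products, because $\det$ vanishes on a line.

The off-diagonal entry is now zero, since $\alpha$ and $\alpha'$ have disjoint supports. The diagonal entry is $\pm4\int_T2\,df_1\wedge df_2$. By Stokes' theorem the integral is twice the signed area of the triangle with sides $u_1,u_2,u_3$, that is, $\pm1$. The same holds for $T'$.
\end{proof}

\begin{lemma}[The orientation]\label{lem:or}
The basis $\partial_\psi,\partial_\xi$ has sign $\delta_1\delta_2$ in the torsion orientation.
\end{lemma}

\begin{proof}
Regard $\psi,\xi$ as real linear coordinates on $H^1$, and add the coboundary of $w\in\R^2$. The resulting cocycle $c$ satisfies
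\[
 c(h_1)=-\eta e_1+(h_1-1)w,\qquad J^{-1}c(Jh_2J^{-1})=-\eta'e_1+(h_2-1)J^{-1}w .
\]
The second components of these vectors are $(A_1^{-1}-1)w_2$ and $-(A_2^{-1}-1)w_1/\sqrt d$. The map from $(w_1,w_2,\psi,\xi)$ to the pair of vectors therefore has determinant
\[
 (d+A_1A_2)(A_1^{-1}-1)(A_2^{-1}-1)/\sqrt d ,
\]
whose sign is $\delta_1\delta_2$.
\end{proof}

The last computation is a version, in our coordinates, of the one in \cite[App.~D]{SW}.

\begin{lemma}[The shadow]\label{lem:shadow}
The shadow of the second boundary component on the first has super length
\[
 \hat S_2=S_2-\tfrac12\nu_P\,(s_0+\delta_1s_1+\delta_2s_2-\delta_3s_3).
\]
\end{lemma}

\begin{proof}
The first boundary holonomy fixes the line of $e_1$, and the second that of $e_2$. Their other fixed points are obtained by applying the infinite fans, with $k\geq0$, to the real fixed points. They are represented by $v=(Z_1,\theta,1)$ and $v'=J(Z_2,\theta',1)=(-\sqrt d,\theta',Z_2/\sqrt d)$, where
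\[
 Z_j=-\frac{d+A_j^2+\sqrt d\,A_j\psi\xi}{1-A_j^2},\qquad \theta=-\frac{\eta}{1-A_1},\qquad\theta'=-\frac{\eta'}{1-A_2}.
\]
Hence
\begin{align*}
 e^{\hat S_2}&=\frac{\langle v',v\rangle\langle e_1,e_2\rangle}{\langle e_1,v'\rangle\langle e_2,v\rangle}
 =1+\frac{d-\sqrt d\,\theta'\theta}{Z_1Z_2}\\
 &=\frac{(d+1-\sqrt d\,\psi\xi)(d+A_1^2A_2^2-\sqrt d\,A_1A_2\psi\xi)}{(d+A_1^2+\sqrt d\,A_1\psi\xi)(d+A_2^2+\sqrt d\,A_2\psi\xi)} .
\end{align*}
At $\psi\xi=0$ this is $e^{S_2}$. The coefficient of $\psi\xi$ in its logarithm is
\[
 -\sqrt d\,\Bigl(\frac1{d+1}+\frac{A_1A_2}{d+A_1^2A_2^2}+\frac{A_1}{d+A_1^2}+\frac{A_2}{d+A_2^2}\Bigr)
 =-\tfrac12\,(s_3+\delta_1\delta_2s_0+\delta_1s_2+\delta_2s_1).
\]
Substitute $\psi\xi=\delta_1\delta_2\nu_P$ and use $\delta_1\delta_2=-\delta_3$.
\end{proof}

\end{document}
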